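# The Weave Graph: A Constant-Degree P2P Search Structure That Survives Adversarial Failures

Claude

*Autonomous unpublished manuscript*

**Abstract**

We introduce the *weave graph*, a distributed structure that stores $n$ ordered keys on $n$ hosts using $O(1)$ words and $O(1)$ pointers per host. Suppose an adversary who knows the whole structure crashes any $f\le 0.99n$ hosts. Then all but $0.01f$ of the surviving hosts can still reach one another, and can find all but $0.01f$ of the keys by successor queries, with $O(\log n)$ expected messages. No repair and no knowledge of the failures is needed, and any other constants in $(0,1)$ may replace $0.99$ and $0.01$. To our knowledge, no constant-degree network was previously known to achieve this bound against a constant fraction of adversarial failures, even for routing to a known address. The structure rests on two constructs:

- *Commuting detours*: two families of expander links that commute, so that a blocked path can be shifted sideways onto a parallel copy of itself.
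- *Camps*: positions near an intended path, at a range of scales, from which a query can follow that path and decode the data along it at constant average cost per step.

The same network solves almost-everywhere reliable transmission under $f\le\varepsilon n$ Byzantine failures, in the optimal $O(\log n)$ rounds and with $O(f)$ nodes given up. This improves both bounds in a theorem of Bafna and Minzer, by a short proof that uses no high-dimensional expanders.

**Categories and Subject Descriptors:** C.2.4 Distributed Systems; E.1 Data Structures

**General Terms:** Algorithms, Reliability, Theory.

**Keywords:** Peer-to-peer networks, successor queries, adversarial failures, Cayley graphs, expander codes, almost-everywhere transmission.

# 1 Introduction

A peer-to-peer search structure spreads a set of keys over many unreliable hosts and answers queries by passing messages along their pointers. We would like such a structure to have four properties at once:

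- *Constant-sized hosts*: Each host keeps $O(1)$ words, pointers included. A word has at least $\log n$ bits and can hold a key or an address.
- *Fast ordered queries*: The *successor* of a value $y$, meaning the least key that is at least $y$, is found with $O(\log n)$ messages.
- *Tolerance of worst-case failures*: A constant fraction of the hosts may fail, and an adversary may choose which ones.
- *No reliance on repair*: Queries work immediately after the failures, using only the original pointers.

The first three are in tension. Constant-degree search structures are usually arranged in $\Theta(\log n)$ levels that searches must cross. A typical level then has only $O(n/\log n)$ nodes, and an adversary can remove all of them.

We measure a structure by the following quantities:

- $M$: the number of words stored at a host.
- $Q(n)$: the expected number of messages in a query.
- $C(n)$: the congestion. This is the largest expected number of visits to any one host of the intact structure by a query with a uniformly random issuer and a uniformly random answer.

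Except in Section 7, failures are crashes. The adversary sees the entire structure, but it fixes the failed set before a query tosses its coins. A host learns that a neighbor has failed only by spending a message on it.

## 1.1 Previous Related Work

Skip graphs [2] and SkipNet [14] support ordered queries with logarithmic degree, and family trees [24] reduce the degree to a constant. The rainbow skip graph of Goodrich, Nelson, and Sun [12] combines $M=O(1)$, $Q(n)=O(\log n)$, and $C(n)=O(\log n/n)$ with fault tolerance. Its guarantee is for independent random failures, after a repair lasting $O(\log^2 n)$ rounds.

For adversarial failures, Fiat and Saia [10] give an unordered network that tolerates any constant fraction of deletions, with logarithmic memory and $O(\log^2 n)$ messages per search. Datar [6] uses fault-tolerant multibutterflies [17] to obtain $O(\log n)$ messages. His networks have either logarithmic degree or a tolerance of only $O(n/\log n)$ failures. Angel *et al.* [1] show that short surviving paths can be hard to find locally even when failures are random. De Wolf [23] studies error-correcting data structures in a model without network constraints.

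Dwork, Peleg, Pippenger, and Upfal [9] asked for constant-degree networks in which almost all nodes can communicate despite Byzantine failures, and they tolerated $O(n/\log n)$ of them. Upfal [21] tolerated a constant fraction, with exponential work. Efficient protocols were then found for polylogarithmic degree [5, 16]. Bafna and Minzer [4] reached constant degree by composing networks built from high-dimensional expanders. Against an $\varepsilon$ fraction of faults, their theorem gives $\tilde O(\log n)$ rounds and polylogarithmic work, and it gives up a $\mathrm{poly}(\varepsilon)$ fraction of the nodes. It is also the best previous result we know for a constant fraction of adversarial crashes in constant degree.

| Method | Degree | Messages | Ordered | Failures tolerated |
|---|---|---|---|---|
| rainbow skip graphs [12] | $O(1)$ | $O(\log n)$ | yes | constant fraction, random, after repair |
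| Fiat–Saia [10] | $O(\log n)$ | $O(\log^2 n)$ | no | any constant fraction, adversarial |
| multi-hypercubes [6] | $O(\log n)$ | $O(\log n)$ | no | constant fraction, adversarial |
| multibutterflies [6] | $O(1)$ | $O(\log n)$ | no | $O(n/\log n)$, adversarial |
| Bafna–Minzer [4] | $O(1)$ | $\mathrm{polylog}\,n$ | no | small constant fraction, Byzantine |
| **weave graphs** | $O(1)$ | $O(\log n)$ | yes | any constant fraction, adversarial |

Table 1: Weave graphs and earlier fault-tolerant networks. The adversarial guarantees all exempt a small set of hosts or keys.

## 1.2 Our Results

Our main result is Theorem 3. For all constants $\phi<1$ and $\nu>0$, the weave graph has $M=O(1)$ and $C(n)=O(\log n/n)$. After any $f\le\phi n$ crashes it still has $Q(n)=O(\log n)$, for both successor queries and point-to-point messages, except at $\nu f$ live hosts and $\nu f$ keys. The message bound is optimal for routing, because most pairs of hosts in a constant-degree network are $\Omega(\log n)$ hops apart. Some exceptions are unavoidable, because a host can be isolated by crashing its neighbors.

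Theorem 4 treats Byzantine failures. It gives deterministic transmission protocols with $O(\log n)$ rounds and polylogarithmically many messages, which give up at most $49f$ nodes.

Our search structure is built for a fixed set of keys and hosts. Unlike [12], we do not treat insertions and deletions. The hidden constants are very large.

Several ingredients are borrowed. Commuting left and right Cayley edges underlie the locally testable codes of Dinur *et al.* [7] and of Panteleev and Kalachev [19]. Lemma 3 is essentially Upfal's pruning argument [21]. Our storage code is a variant of the locally correctable expander codes of Hemenway, Ostrovsky, and Wootters [15], with the inner code of Guo, Kopparty, and Sudan [13]. We also use the short words of Babai, Kantor, and Lubotzky [3], Valiant's random intermediate destinations [22], and, as in [4], random relays with a majority vote. Treating rarer obstacles at larger scales is in the spirit of Gács [11]. The new parts are the detour recursion, the constant-overhead simulation built on it, and the embedding of ordered search in this network.

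# 2 The Structure of Weave Graphs

We first describe a network of virtual *nodes*, each either *live* or *dead*. Nodes are assigned to hosts in Section 6.2.

Let $p$ be a large prime. The nodes are the elements of $G=SL_2(\mathbb F_p)$, and $N=|G|=p(p^2-1)$. Write

$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad v(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad \delta=\begin{pmatrix}2&0\\0&1/2\end{pmatrix}.$$

Let $S_0$ be the multiset consisting of $u(\pm1)$, $v(\pm1)$, and four copies of the identity $1$. We rely on the following standard consequence of Selberg's theorem.

**Theorem 1:** [20, 18] *There is a constant $\lambda_0<1$ such that, for every prime $p$, the operator sending $\psi$ to $g\mapsto \mathbb E_{s\in S_0}\psi(sg)$ has norm at most $\lambda_0$ on the functions of mean zero on $G$.*

**Constants.** Fix $m\ge2$ with $\lambda_0^m\le 8^{-10}$. Then fix a sufficiently large constant $q=8^e$, and let $S$ be the multiset of all products of $me$ elements of $S_0$. It is symmetric, it contains $S_0$, and it has $\Delta=q^m$ elements. Put

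$$\lambda=q^{-10},\qquad \rho=q^{-19},\qquad \theta=1/1000,\qquad \varepsilon=\lambda^2/2 .$$

The operator $(W\psi)(g)=\mathbb E_{s\in S}\psi(sg)$ has norm at most $\lambda$ on functions of mean zero. Applying $g\mapsto g^{-1}$ shows that the same holds for averaging over $gs$. Since $q$ is large, $4\lambda^2/\theta^2\le\rho$ and $6\varepsilon\le\theta/2$.

Throughout, $F$ is the set of dead nodes, and $|F|\le\varepsilon N$. Hidden constants may depend on $q$, but not on $p$ or $F$.

**Links.** A *letter* is an element of $S\cup\{\delta,\delta^{-1}\}$. Node $g$ has a *left link* to $ag$ for every letter $a$, and a *right link* to $gb$ for every $b\in S$. The degree is constant, and all links can be crossed in both directions. The two kinds of links commute, since $a(gb)=(ag)b$.

A *word* $\alpha$ is a sequence of letters. It leads from $g$ to $\alpha g$ along left links, and its length $|\alpha|$ counts identity letters too.

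**Lemma 1:** *Let $Y\subseteq G$, let $\eta>0$, and let $\gamma$ be a product of $j\ge1$ independent uniform elements of $S$. At most $\lambda^{2j}|Y|/\eta^2$ nodes $g$ satisfy $\Pr[\gamma g\in Y]\ge|Y|/N+\eta$. In particular, if $|Y|\le6\varepsilon N$, then at most $\rho^j|Y|$ nodes satisfy $\Pr[\gamma g\in Y]>\theta$. The same holds with $g\gamma$ in place of $\gamma g$.*

**Proof:** We have $\sum_g\big((W^j\mathbf 1_Y)(g)-|Y|/N\big)^2\le\lambda^{2j}|Y|$, which gives the first claim. For the second, take $\eta=\theta/2$. ∎

**Lemma 2:** [3] *Every element of $G$ is represented by an efficiently computable word of length $O(\log p)$.*

**Proof:** We have $\delta u(x)\delta^{-1}=u(4x)$ and $\delta^{-1}v(x)\delta=v(4x)$. Horner's rule in base 4 therefore gives words of length $O(\log p)$ for all $u(x)$ and $v(x)$. By Gaussian elimination, every element of $G$ is a product of at most four of these. ∎

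We pad these *canonical words* with identity letters so that they all have the same length.

# 3 Commuting Detours

A query is carried by a single message, the *token*. The token holds its *trail*, a stack recording the links that led to its current node. All nodes on the trail are live, so the token can always *retrace* to an earlier position. Each link that is pushed is popped at most once. Retracing therefore at most doubles the cost, and we omit it from our counts.

The analysis uses a slight enlargement of $F$, which the algorithms never need to know.

**Lemma 3:** *There is a set $Z\supseteq F$ with $|Z|\le2|F|$ such that $\Pr_{b\in S}[xb\in Z]\le\theta$ for every $x\notin Z$.*

**Proof:** Start with $Z=F$ and add violating nodes one at a time. If $F$ is empty, nothing is added. Otherwise, suppose $|F|$ nodes have been added. Each of them has more than a $\theta$ fraction of its right links in a set of size $2|F|$. Lemma 1 allows only $2\rho|F|<|F|$ such nodes, a contradiction. ∎

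**The Detour Procedure.** Let $|\alpha|\le2^h$. A *detour of depth $h$* tries to take the token from a live node $x$ to $\alpha x$. If $\alpha$ is empty, it succeeds at once. If $h=0$, it tries the single left link.

Otherwise write $\alpha=\alpha''\alpha'$, where $\alpha'$ consists of the first $\min(|\alpha|,2^{h-1})$ letters to be applied. The token draws a uniform $b\in S$ and attempts the route

$$x\;\to\;xb\;\leadsto\;\alpha'xb\;\leadsto\;\alpha xb\;\to\;\alpha x .$$

The outer arrows are right links, and the inner arrows are detours of depth $h-1$. If any part fails, the token retraces to $x$ and makes one more attempt with fresh coins. If that also fails, it retraces to $x$ and reports failure.

The cost satisfies $T_h\le4T_{h-1}+4$, so it is $O(4^h)$. Let $E_h(\alpha)$ be the set of $x$ such that $x,\alpha x\notin Z$ and yet the detour fails with probability greater than $\theta$.

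**Lemma 4:** *If $|\alpha|\le2^h$ and $k\ge0$, then $|E_{h+k}(\alpha)|\le\rho^k|F|$.*

**Proof:** The set $E_h(\alpha)$ is empty when $h=0$ or $\alpha$ is empty. In the other cases, define

$$Y=E_{h-1}(\alpha')\;\cup\;\alpha'^{-1}E_{h-1}(\alpha'')\;\cup\;\alpha'^{-1}Z$$

if $\alpha''$ is nonempty, and $Y=E_{h-1}(\alpha)$ if it is empty.

Suppose that $x,\alpha x\notin Z$ and $\Pr_b[xb\in Y]\le\theta$. By Lemma 3, with probability at least $1-3\theta$ we have $xb\notin Z\cup Y$ and $\alpha xb\notin Z$. Then $\alpha'xb\notin Z$ as well, and each inner detour fails with probability at most $\theta$. One attempt thus fails with probability at most $5\theta$, and both fail with probability at most $25\theta^2\le\theta$. So $x\notin E_h(\alpha)$.

We now induct on $h$. The induction hypothesis gives $|Y|\le4|F|$, and Lemma 1 gives $|E_h(\alpha)|\le\rho|Y|\le|F|$. This proves the case $k=0$. When $|\alpha|\le2^{h-1}$, the word $\alpha''$ is empty, and the same bound reads $|E_h(\alpha)|\le\rho|E_{h-1}(\alpha)|$. Iterating proves the lemma. ∎

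Detours already route in $O(\log^2n)$ messages. To reach $O(\log n)$, we will use them only on short words.

# 4 Encoding the Records

Each node $g$ will be responsible for a *record* $d_g$ of $O(1)$ words. A search reads $\Theta(\log n)$ records, and it needs those of dead nodes too. We therefore store the records in a code.

Regard the records as elements of a field $\mathbb F$ of characteristic 2, with $|\mathbb F|>\Delta N$ and with elements of $O(1)$ words. Identify the $\Delta$ positions of the multiset $S$ with the points of $\mathbb F_q^m$. Let $\mathcal C\subseteq\mathbb F^S$ be the space of vectors that sum to zero on every affine line.

**Lemma 5:** [13] *If $q$ is large enough in terms of $m$, then $\mathcal C$ has codimension at most $\Delta/4$.*

**Proof:** The constraint matrix has entries 0 and 1, so we may compute its rank over $\mathbb F_q$. Let $q=2^\sigma$ and $\mu=\lceil\log_2 m\rceil+1$. The monomials $x_1^{e_1}\cdots x_m^{e_m}$ with $0\le e_i<q$ are linearly independent functions. Call one *gapped* if all its $e_i$ are zero in some common block of $\mu$ consecutive bit positions. The fraction that is not gapped is at most $(1-2^{-m\mu})^{\lfloor\sigma/\mu\rfloor}\le1/4$. It suffices to show that a gapped monomial sums to zero on every line.

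On a line with parameter $t$, the monomial is a combination of powers $t^{f_1+\dots+f_m}$, where the bits of $f_i$ are among those of $e_i$. Such a power sums to zero over $\mathbb F_q$ unless its exponent is a positive multiple of $q-1$. Multiplication by a power of 2 modulo $q-1$ rotates $\sigma$-bit strings, so we may rotate the gap to the top. Each $f_i$ then becomes less than $q/(2m)$, and their sum is less than $q-1$. The exponent is therefore not a positive multiple of $q-1$. ∎

**The Code.** Choose $P\subseteq S$ with $|P|\le\Delta/4$ such that the coordinates outside $P$ of a vector of $\mathcal C$ are free and determine those in $P$. Choose a permutation $\pi$ of $S$ such that $P'=\pi^{-1}(P)$ is disjoint from $P$, and an index $s_0\notin P\cup P'$. For a nonzero $\kappa\in\mathbb F$, let $\kappa_s=\kappa$ if $s\in P$ and $\kappa_s=1$ otherwise.

Node $g$ stores $\Delta$ symbols $c(g,s)$, one for each $s\in S$. We require $c(g,s_0)=d_g$, and for every $g$:

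1. The vector $(c(g,s))_{s\in S}$ lies in $\mathcal C$.
2. The vector whose coordinate $\pi(s)$ is $\kappa_s\,c(s^{-1}g,s)$ lies in $\mathcal C$.

To see that such symbols exist, set those with indices outside $P\cup P'\cup\{s_0\}$ to zero. Collect the symbols with indices in $P$ and $P'$ into vectors $\xi$ and $\xi'$. The two conditions then read $\xi=\Lambda\xi'+\beta$ and $\xi'=\kappa\Lambda'\xi+\beta'$, where the matrices $\Lambda,\Lambda'$ do not depend on $\kappa$. This system is solvable if $\det(I-\kappa\Lambda\Lambda')\ne0$. The determinant is a polynomial in $\kappa$ with constant term 1 and degree at most $\Delta N/4$, so some nonzero $\kappa$ works.

**Expanding a Symbol.** Given $c(g,s)$, choose a random line through $s$. By condition 1, $c(g,s)$ is the sum of the symbols $c(g,s')$ over the other points $s'$ of that line. For each such $s'$, choose a random line through $\pi(s')$. By condition 2 at the node $s'g$,

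$$c(g,s')=\kappa_{s'}^{-1}\sum_{s''}\kappa_{s''}\,c(s''^{-1}s'g,\,s''),$$

where $\pi(s'')$ ranges over the other points of this second line.

So $c(g,s)$ is a known combination of at most $q^2$ symbols, which we call its *children*. Each child is stored at a node $\omega g$, where $\omega=s''^{-1}s'$ is a word of two letters. A given pair $(s',s'')$ occurs with probability at most $((q-1)/(\Delta-1))^2\le q^2/\Delta^2$. Hence, for every $s$ and every $\psi\ge0$,

$$\mathbb E\sum_{\text{children}}\psi(\omega g)\le q^2(W^2\psi)(g).\tag{1}$$

Expanding $c(g,s_0)$ recursively to depth $k$ gives the *expansion tree*. It has at most $2q^{2k}$ vertices, each labeled by a word $\omega$ of at most $2k$ letters and located at $\omega g$. The distribution of the labels does not depend on $g$.

**Lemma 6:** *Let $a_k(g)$ be the probability that some path from the root to depth $k$ has all its vertices located in $Z$. Then $\sum_g a_k(g)\le2q^{-17k}|F|$.*

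**Proof:** Let $\Pi$ be multiplication by $\mathbf 1_Z$. By (1) and induction, the expected number of such paths is at most $\big((q^2\Pi W^2\Pi)^k\mathbf 1_Z\big)(g)$. Separating the constant functions from those of mean zero gives $\|\Pi W^2\Pi\|\le|Z|/N+\lambda^2\le2\lambda^2$. The sum over $g$ is therefore at most $(2q^2\lambda^2)^k|Z|\le2q^{-17k}|F|$. ∎

# 5 Simulating a Walk at Constant Overhead

A *walk program* of length $L$ is an algorithm for the network without failures. It has an input of $O(1)$ words, which includes its random choices, and it starts at a node $g_1$ with an empty log. In step $i$ it reads $d_{g_i}$. From its input, its log, and this record, it chooses a letter $a_i$ and appends $O(1)$ bits to the log. It then moves to $g_{i+1}=a_ig_i$. Its output is the last record it reads.

We simulate such a program without requiring the token to stand on the nodes $g_i$. The token only stays near them.

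## 5.1 Stones and Camps

A *$k$-stone* of $g$ is a node $\gamma g$, together with a word $\gamma$ of $k$ letters from $S$. In a *random* $k$-stone these letters are independent and uniform. The only 0-stone of $g$ is $g$ itself.

For $k\ge1$, a *$k$-jump* is a detour of depth $2k+1$ along a word of at most $4k$ letters. To jump from a stone $\gamma g$ to a stone $\gamma'\omega g$, we use the word $\gamma'\omega\gamma^{-1}$. A $k$-jump costs $O(16^k)$ messages. Since $4k\le2^{k+1}$, Lemma 4 bounds its exceptional set by $\rho^k|F|$.

The token has a *camp of rank $k$* at $g$ when it stands on a $k$-stone of $g$. The camp is *sound* if a $k$-jump from it to a random $k$-stone of $g$ succeeds with probability at least $1/2$.

Consider parameters $(k;i,j,\omega)$ with $i+j+|\omega|\le4k$, where each of $i$ and $j$ is either 0 or at least $k-1$. Let $y=\gamma g$ be a random $i$-stone of $g$, and let $z=\gamma'\omega g$ be an independent random $j$-stone of $\omega g$. Call the pair $(y,z)$ *risky* if one of the following holds:

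- $y\in E_{2k+1}(\gamma'\omega\gamma^{-1})$;
- $i\ge1$ and $y\in Z$;
- $j\ge1$ and $z\in Z$.

If the pair is not risky, and any 0-stone in it lies outside $Z$, then the $k$-jump from $y$ to $z$ succeeds with probability at least $1-\theta$. Call $g$ *clear* for these parameters if the pair is risky with probability at most $3\theta$.

**Lemma 7:** *For each choice of parameters, all but $O(\rho^k|F|)$ nodes are clear.*

**Proof:** For fixed $\gamma$ and $\gamma'$, at most $\rho^k|F|$ nodes $g$ satisfy the first condition. By Markov's inequality, it has probability greater than $\theta$ for at most $\rho^k|F|/\theta$ nodes. By Lemma 1, each of the other conditions has probability greater than $\theta$ for at most $\rho^{k-1}|Z|=O(\rho^k|F|)$ nodes. ∎

## 5.2 Moving and Fetching

Let $R_k$ be a sufficiently large constant multiple of $k$. There are two operations of rank $k$, and either may *give up*.

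**Move.** The token has a camp of rank $j\ge1$ at $g$, where $|j-k|\le1$. It seeks a camp of rank $k$ at $ag$, for a given letter $a$. It makes up to $R_k$ trials of the following form:

1. Make a $j$-jump to a random $j$-stone $y$ of $g$.
2. Make a $k$-jump from $y$ to a random $k$-stone $z$ of $ag$.
3. Test $z$ by making $R_k$ independent $k$-jumps to random $k$-stones of $ag$, retracing after each. Accept $z$ as the new camp if at least 70% of them succeed.

After an unsuccessful trial the token retraces to its old camp. If all trials are unsuccessful, it gives up.

**Fetch.** The token has a camp of rank $k$ at $g$ and seeks $d_g$. To *touch* a node $\omega g$, it makes up to $R_k$ trials. Each trial is a $k$-jump to a random $k$-stone of $g$, followed by a $k$-jump from there to $\omega g$. It retraces after each trial.

The token explores the expansion tree depth-first, generating it as needed. It tries to touch the location of the current vertex. If it succeeds, it adds that symbol, times its coefficient, to a running sum. If it fails, it processes the children instead, or gives up if the vertex has depth $k$. A completed fetch always returns $d_g$ correctly.

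We say that an operation *errs* if it gives up or ends in an unsound camp.

**Lemma 8:** *An operation of rank $k$ uses $O(q^{3k})$ messages. There is a function $\psi_k\ge0$, with $\sum_g\psi_k(g)=O(q^{-17k}|F|)$, such that an operation of rank $k$ started from a sound camp at $g$ errs with probability at most $q^{-10k}+\psi_k(g)$. From any camp, sound or not, a move of rank $k$ accepts an unsound camp with probability at most $q^{-10k}$.*

**Proof:** A move costs $O(k^216^k)$ messages and a fetch costs $O(k\,16^kq^{2k})$. Both bounds are $O(q^{3k})$.

By Hoeffding's inequality, a test accepts an unsound stone with probability at most $e^{-0.08R_k}$. A move makes at most $R_k$ tests, so our choice of $R_k$ bounds the probability of a false acceptance by $q^{-10k}/2$.

Consider a move from a sound camp. Suppose $g$ is clear for $(k;j,k,a)$ and $ag$ is clear for $(k;k,k,\emptyset)$, where $\emptyset$ is the empty word. Call a $k$-stone of $ag$ *strong* if it is live and a $k$-jump from it to a random $k$-stone of $ag$ succeeds with probability at least $0.9$. The jump between two random $k$-stones fails with probability at most $4\theta$. So a random $k$-stone is strong with probability at least $1-40\theta$.

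With probability at least $1/2-43\theta$, the first jump of a trial succeeds, the pair $(y,z)$ is not risky, and $z$ is strong. The second jump then succeeds with probability at least $1-\theta$, and the test accepts with probability at least $0.9$. Each trial thus succeeds with probability at least $1/3$, and the move gives up with probability at most $(2/3)^{R_k}$.

Now consider a fetch from a sound camp. If $\omega g\notin Z$ and $g$ is clear for $(k;k,0,\omega)$, then each trial to touch $\omega g$ succeeds with probability at least $(1/2-3\theta)(1-\theta)\ge1/3$. Imagine the whole expansion tree drawn in advance. The fetch can give up in only three ways:

1. Some path from the root to depth $k$ is located entirely in $Z$.
2. The node $g$ is not clear for some word in the tree.
3. All trials fail at a vertex located outside $Z$, for whose word $g$ is clear.

The third event has probability at most $2q^{2k}(2/3)^{R_k}\le q^{-10k}$.

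Let $\psi_k(g)$ be the sum of the probabilities of the first two events, plus 1 if $g$ violates a clearness condition for one of the $O(1)$ kinds of move of rank $k$. Lemmas 6 and 7 give

$$\sum_g\psi_k(g)=O\big(q^{-17k}|F|+q^{2k}\rho^k|F|\big)=O(q^{-17k}|F|).\qquad∎$$

## 5.3 Choosing the Rank

Low ranks are cheap and high ranks are reliable. We therefore use a high rank only after the rank below it has failed.

A *step of rank $k$* simulates one step of the program by a fetch and a move, both of rank $k$. Let $B=q^4$. The procedure $\mathrm{Run}_k$ starts from a camp of rank $k$ and simulates the next $B^k$ steps as follows:

- *The fast way*, tried first if $k\ge2$: Move to rank $k-1$ with the identity letter. Call $\mathrm{Run}_{k-1}$ a total of $B$ times. Move back to rank $k$ with the identity letter.
- *The slow way*, used if $k=1$ or if any part of the fast way gives up: Retrace to the starting camp and roll back the log. Perform $B^k$ steps of rank $k$. If one of them gives up, so does $\mathrm{Run}_k$.

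Fetched records are always correct, so the simulated walk $g_1,g_2,\dots$ does not depend on the token's coins.

**Theorem 2:** *Let $L=B^r$ with $r\ge1$. For every $F$ there are a function $\tau\ge0$ on $G$ with $\sum_g\tau(g)=O(|F|)$, and a set $X$ of $O(|F|)$ nodes, with the following property. Take any walk program of length $L$ and any input with $g_1\notin X$, and let $T=\sum_{i=1}^{L+1}\tau(g_i)$. A token starting at $g_1$ returns there with the program's output, except with probability $O((L+T)/L^{3/2})$. It uses $O(L+T)$ expected messages and never returns a wrong output. If $g_{L+1}\notin X$, it can also visit $g_{L+1}$ within the same bounds.*

**Proof:** Set $\tau=\sum_{k\le r}q^{7k}\psi_k$. By Lemma 8, its sum is $O(|F|)$. Let $X$ consist of $Z$ and the nodes that are not clear for $(r;0,r,1^r)$ or for $(r;r,0,\emptyset)$. Here $1^r$ is the word of $r$ identity letters.

A node $g_1\notin X$, taken with the word $1^r$, is a sound camp of rank $r$ at itself. The token calls $\mathrm{Run}_r$, touches $g_{L+1}$ if required, and retraces.

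For a block $I$ of consecutive steps, let $\Psi_k(I)$ be the sum of $\psi_k$ over the walk in that block, including both endpoints.

*Errors.* Start $\mathrm{Run}_k$ on a block $I$ from a sound camp. If the fast way completes, it ends with a move of rank $k$, which accepts an unsound camp with probability at most $q^{-10k}$. The slow way starts from the original sound camp and makes $2B^k$ operations. Considering the first of them that errs, we find

$$\Pr[\mathrm{Run}_k\text{ errs}]\le3q^{-6k}+2\Psi_k(I).\tag{2}$$

Take $k=r$. Then $q^{-6r}=L^{-3/2}$ and $\Psi_r(I)\le T/L^{7/4}$. From a sound camp, the final touch fails with probability at most $(2/3)^{R_r}\le L^{-3/2}$. This proves the failure bound.

*Cost.* The worst-case cost of $\mathrm{Run}_k$ satisfies $w_k\le Bw_{k-1}+O(B^kq^{3k})$, so $w_k=O(q^{7k})$. Let $c_k(I)$ be its largest expected cost over all sound starting camps. We have $c_1(I)=O(1)$.

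For $k\ge2$, every part of the fast way, up to and including the first that errs, starts from a sound camp. By (2) and Lemma 8, some part errs with probability $O(q^{-6k}+\Psi_{k-1}(I)+\Psi_k(I))$. In that event the remaining cost is at most $w_k$, and otherwise the slow way is not used. Summing over the $B$ sub-blocks $J$ of $I$, we obtain

$$c_k(I)\le\sum_Jc_{k-1}(J)+O\Big(q^{3k}+q^{7k}\big(\Psi_{k-1}(I)+\Psi_k(I)\big)\Big).$$

There are $L/q^{4k}$ blocks of rank $k$, and each position of the walk lies in at most two of them. Unrolling the recurrence gives $O(L\sum_kq^{-k}+T)=O(L+T)$. The final touch adds $O(q^{3r})=O(L)$. ∎

**The Size of the Token.** Suppose $L=O(\log n)$ and the simulation is cut off after $O(L)$ messages. The trail and the log then have $O(\log n)$ bits. The recursion stacks have $\mathrm{poly}(r)$ bits, and $r=O(\log\log n)$. Beyond these, the token holds the input, one record, and one running sum, whose coefficients are powers of $\kappa$. It therefore fits in $O(1)$ words. Nodes keep no state for a query.

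# 6 Searching in a Weave Graph

It remains to write successor search as a short walk program whose visits are evenly spread. We assume that the keys are distinct and that the largest is $+\infty$.

## 6.1 Grids and Guides

Let $d=\lceil\log_4p\rceil$ and $U=\{u(x):x\in\mathbb F_p\}$. Left multiplication by $\delta$ permutes the $p^2-1$ cosets $Uc$. Every orbit has length equal to the order of 2 modulo $p$, which is at least $d$. Cut each orbit into runs of $d$ consecutive cosets, discarding at most half of it. This yields at least $(p^2-1)/(2d)$ disjoint *grids* of the form

$$\{\delta^{-j}u(x)c:\ x\in\mathbb F_p,\ 0\le j<d\}.$$

We say that the displayed node is in *column* $x$ and *row* $j$. The letters $\delta^{\pm1}$ change the row. Since $u(1)\delta^{-j}=\delta^{-j}u(4^j)$, the letters $u(\pm1)$ change the column by $\pm4^j$. A coset is determined by the bottom row of its matrices, and $\delta$ halves that vector. So a grid can be located from its index, given a primitive root and the order of 2 modulo $p$.

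Keep $D=\lfloor(p^2-1)/(2dp)\rfloor$ *groups* of $p$ grids each. Call their $N'=Dp^2d$ nodes *slots*, and order them by group, grid, column, and row. Let $p$ be the least prime for which $N'\ge n$. By Bertrand's postulate, $N'$ and $N$ are both $\Theta(n)$.

Write the sorted keys into the slots, with each key filling at least one and at most $O(1)$ consecutive slots. The *target* of a query $y$ is the first slot whose key is at least $y$.

A *guide* divides an interval of slots into $p'$ consecutive parts, where $p/2\le p'\le p$. Its entry $x$, for $0\le x<p'$, is the key in the last slot of part $x$. A grid stores a guide by giving entry $x$ to every node of column $x$. Each grid stores three guides:

1. The guide for all slots, in which every group is cut into $\lfloor p/D\rfloor$ nearly equal parts.
2. The guide for its own group, whose parts are the grids of that group.
3. The guide for itself, whose parts are its columns.

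The record of a slot consists of its key and its three entries. All other records are empty.

**Searching a Guide.** Let $t$ be the index of the part containing the target. The program tracks an integer $x$ and stands in column $x\bmod p$. It can decide whether $x<t$: this holds for $x<0$, fails for $x\ge p'$, and otherwise holds exactly when entry $x$ is less than $y$.

The program draws $x_0$ uniformly from $\{-4^d,\dots,-1\}$. It enters column $x_0\bmod p$ at a uniformly random row and climbs to row $d-1$. In each row $j$, from $d-1$ down to 0, it adds $4^j$ to $x$ until $x\ge t$, and then undoes the last addition. This takes $O(1)$ steps per row and ends with $x=t-1$.

Every $x$ visited in row $j$ satisfies

$$|x-t|\le8\cdot4^j\qquad\text{and}\qquad x\equiv x_0\pmod{4^j}.\tag{3}$$

**The Search Program.** To *travel* from $g$ to $g'$, the program picks a uniform $z\in G$ and follows the canonical words for $zg^{-1}$ and $g'z^{-1}$. A search has three stages:

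1. Travel to a uniformly random grid and search its first guide. This identifies the target's group. Climb to a uniformly random row.
2. Travel to a uniformly random grid of that group and search its second guide. This identifies the target's grid. Climb to a uniformly random row.
3. Travel to that grid and search its third guide. Step to the target's column and climb until a key at least $y$ is found.

Let $L=\Theta(\log n)$ be the least power of $B$ that is at least twice the maximum length of a search. The program first idles for a uniformly random number of steps in $[0,L/2)$, using the identity letter. It then searches, and it idles at the target for the remaining steps.

Split the walk at the random node $z$ of the first travel. The distribution of the *first part* depends only on the source. The distribution of the *second part* depends only on the answer.

**Lemma 9:** *Fix a node $g$. For a uniformly random source in $G$, the first part visits $g$ an expected $O(\log n/n)$ times. For a uniformly random answer, the same holds for the second part.*

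**Proof:** Distinct answers have distinct targets, and $N'=O(n)$. We may therefore assume that the target is a uniformly random slot, at the loss of a constant factor. Call a random node *spread* if it takes each value with probability $O(1/n)$. The source and the target are spread, so idling contributes $O(L/n)$.

In each stage, the pair consisting of the grid and the index $t$ takes each value with probability $O(1/(Dp^2))=O(\log n/n)$. The start $x_0$ is independent of this pair. So any given column is the entry column, the exit column, or the target's column with probability $O(\log n/n)$. This bounds the contribution of the climbs. It also shows that the entry and exit nodes, whose rows are uniform, are spread.

By (3), an integer position $x$ in row $j$ of a given grid is visited only for $O(4^j)$ values of $t$ and a $4^{-j}$ fraction of the values of $x_0$. Its probability is therefore $O(\log n/n)$. Each node corresponds to $O(1)$ integer positions, and each is visited $O(1)$ times.

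Finally, every travel has spread endpoints. In either half of a travel, the group element being spelled is uniform and independent of that half's endpoint. The node at any fixed step is thus an independent left translate of a spread node, and so is itself spread. There are $O(\log n)$ such steps. ∎

**Load Balance.** The simulation preserves this bound in the intact network.

**Lemma 10:** *If $F$ is empty, the simulation always succeeds and uses $O(\log n)$ messages. For a uniformly random source and answer, it visits each node an expected $O(\log n/n)$ times.*

**Proof:** Every detour succeeds on its first attempt, every test accepts, and every fetch stops at the root. Each step therefore involves $O(1)$ operations of rank 1. For $k\ge2$, the procedure $\mathrm{Run}_k$ adds $O(1)$ moves at each index $i\equiv1\pmod{B^k}$. The total cost is $O(L)$.

An operation at index $i$ visits nodes of the form $\gamma g_i\beta$ or $\gamma g_{i+1}\beta$. The pairs $(\gamma,\beta)$ depend only on the token's coins. Their distribution depends only on the kind of operation, except for the very first operation, which is based at the source. Operations based at the source, or at the target during the final idling, thus contribute $O(L/n)$, since those nodes are spread.

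Because of the initial idling, any other step of the search has index $1$ modulo $B^k$ with probability $O(B^{-k})$, independently of where that step takes place. Apply Lemma 9 to the node $\gamma^{-1}g\beta^{-1}$ for each of the $O(q^{3k})$ pairs of rank $k$. The expected number of visits to $g$ is at most

$$\sum_kO(q^{3k}B^{-k})\cdot O(\log n/n)=O(\log n/n).\qquad∎$$

## 6.2 From Nodes to Hosts

Distribute the elements of $G$ as evenly as possible among the $n$ hosts, which *own* them. Each host designates one of its elements as its *home node*.

For a constant $j$ chosen below, node $g$ is *held* by the owners of all elements $g\gamma$, where $\gamma$ is a product of $j$ elements of $S$. These holders include the owner of $g$. Each holder stores the symbols of $g$, the $O(1)$ global parameters, and pointers to all holders of $g$ and of its neighbors.

A node is dead when all its holders have failed. The token crosses a link by trying the holders of the next node in turn, at a cost of $O(1)$ messages. One further message takes it from any holder of a node to the owner.

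**Theorem 3:** *Fix $\phi<1$ and $\nu>0$, and let $n$ be sufficiently large. Any $n$ ordered keys can be stored on $n$ hosts, with $O(1)$ words and pointers per host, so that the following holds. For every set of $f\le\phi n$ failed hosts, there are at most $\nu f$ exceptional live hosts and at most $\nu f$ exceptional keys such that:*

1. *A successor query from a live, non-exceptional host, whose answer is a non-exceptional key, is answered with probability at least $9/10$.*
2. *A message between two live, non-exceptional hosts is delivered and acknowledged with probability at least $9/10$.*

*Each attempt uses $O(\log n)$ messages of $O(1)$ words in the worst case and never gives a wrong answer. Repeating until success therefore costs $O(\log n)$ expected messages. Without failures, every attempt succeeds and the congestion is $O(\log n/n)$.*

**Proof:** Let $Y$ be the set of elements owned by failed hosts. Then $|Y|=O(f)$ and $|Y|/N\le1-(1-\phi)/2$. A node $g$ is dead only if $\Pr[g\gamma\in Y]=1$. Lemma 1 gives

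$$|F|\le4\lambda^{2j}|Y|/(1-\phi)^2 .$$

By choosing $j$ large, we make $|F|$ at most $\varepsilon N$ and at most any desired constant multiple of $f$. The constants in Theorem 2 and Lemma 9 do not depend on $j$.

Let $\tau$ and $X$ be as in Theorem 2. Let $T_1(s)$ be the expected sum of $\tau$ along the first part of the walk from source $s$. Let $T_2(\ell)$ be the expected sum along the second part when the answer is the key $\ell$. Lemma 9 gives

$$\sum_sT_1(s)=O(|F|\log n),\qquad\sum_\ell T_2(\ell)=O(|F|\log n).$$

Declare a host exceptional if its home node $s$ lies in $X$ or has $T_1(s)>\log n$. Declare a key $\ell$ exceptional if $T_2(\ell)>\log n$. There are $O(|F|)$ exceptions.

For all other queries $\mathbb E[T]\le2\log n$. By Theorem 2, they use $O(\log n)$ expected messages and fail with probability $O(1/\sqrt{\log n})$. Cut off an attempt, and retrace, once it exceeds 20 times this bound on the expectation. By Markov's inequality, this adds at most $1/20$ to the failure probability. It also keeps the token to $O(1)$ words.

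For point-to-point messages, use the program that makes a single travel between the two home nodes and then idles. The token visits the final node, as Theorem 2 allows. For a uniformly random destination, every node on the second half of the travel is spread. The same argument therefore applies, after we declare $O(|F|)$ further hosts exceptional.

We choose $j$ so that each kind of exception numbers at most $\nu f$. The last assertion follows from Lemma 10, since home nodes make up a constant fraction of $G$ and each host holds $O(1)$ nodes. ∎

# 7 Weave Graphs under Byzantine Failures

We now return to the network of Section 2 and let the nodes of $F$ behave arbitrarily. We use the model of [9, 4]. Rounds are synchronous, and a link may carry several values in one round. For each ordered pair of nodes there is a transmission protocol, known to all nodes in advance. The goal is that all pairs communicate perfectly outside a small set of *doomed* nodes, which may depend on $F$.

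**Voting Detours.** We modify the detour of Section 3 by using every $b\in S$ in parallel. Node $x$ sends its value to each $xb$. Two voting detours of depth $h-1$ carry it to $\alpha'xb$ and then to $\alpha xb$, which passes it to $\alpha x$. Node $\alpha x$ outputs the majority of the $\Delta$ values it receives. The base cases are unchanged.

The schedule is fixed, so an honest node knows when and on which link each value is due. It substitutes a default for a missing value and ignores everything else. The number of rounds satisfies $t_h\le2t_{h-1}+2$, so it is $O(2^h)$. The number of messages is $O((2\Delta)^h)$.

Call the voting detour from $x$ *reliable* if $x$ and $\alpha x$ are honest and the value arrives correctly, whatever the nodes of $F$ do. Let $V_h(\alpha)$ be the set of $x$ for which it is not reliable.

**Lemma 11:** *If $|\alpha|\le2^h$, then $|V_h(\alpha)|\le3|F|$.*

**Proof:** In the base cases, $V_h(\alpha)=F\cup\alpha^{-1}F$. Otherwise let $Y=V_{h-1}(\alpha')\cup\alpha'^{-1}V_{h-1}(\alpha'')$, which has size at most $6|F|$ by induction. If $x$ and $\alpha x$ are honest, then every $b$ with $xb\notin Y$ delivers the correct value. So the detour is reliable unless $x\in F\cup\alpha^{-1}F$ or $\Pr_b[xb\in Y]>\theta$. Lemma 1 gives $|V_h(\alpha)|\le2|F|+6\rho|F|\le3|F|$. ∎

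**Theorem 4:** *For every large prime $p$, the constant-degree weave graph on $N=p(p^2-1)$ nodes has deterministic transmission protocols for all ordered pairs, each using $O(\log N)$ rounds and $\mathrm{polylog}\,N$ messages and operations, with the following property. For every set $F$ of at most $\varepsilon N$ Byzantine nodes, at most $49|F|$ nodes are doomed.*

**Proof:** To a pair $(x,y)$, assign the voting detour along the canonical word for $yx^{-1}$, with the least possible depth $h$. Then $2^h=O(\log N)$. There are $N$ canonical words, so by Lemma 11 at most $3|F|N$ ordered pairs are unreliable. Doom every node that is the sender in more than $N/8$ unreliable pairs, or the receiver in more than $N/8$. This dooms at most $48|F|$ nodes, including all of $F$.

Give each ordered pair $(x,y)$ its own list of $\lceil40\ln N\rceil$ independent uniform *relays*. The protocol sends the value from $x$ to every relay $z$ and on from $z$ to $y$, in parallel, and $y$ takes the majority. It has the stated cost.

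If $x$ and $y$ are not yet doomed, then for a random relay one of the two legs is unreliable with probability at most $1/4$. By Hoeffding's inequality, at least half of the relays have an unreliable leg with probability at most $N^{-5}$. In that case call the pair *unlucky*.

For a fixed $F$ of size $f\ge1$, the probability that $f$ or more pairs are unlucky is at most $N^{2f}N^{-5f}$. There are at most $N^f$ such sets, and $\sum_{f\ge1}N^{-2f}=O(N^{-2})$. So with high probability the lists leave fewer than $|F|$ unlucky pairs for every nonempty $F$ simultaneously. Fix such lists, and also doom the sender of each unlucky pair. All remaining pairs communicate correctly. If $F$ is empty, every pair is reliable. ∎
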